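# The threshold of determinism for one-dimensional wave equations with rough potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the system $\partial_\tau^2u-\partial_x^2u+\nabla V(u)=0$ with a periodic potential $V$ on $\mathbb R^n$, a Brownian initial position and a white noise initial velocity. For every bounded measurable $V$, all bounded smooth approximations of $V$ lead to the same solution, which is a function of the initial datum.

We then show that this regularity is optimal. For $n\geqslant10$ and every small $\varepsilon>0$, we construct a potential of Besov regularity $-\varepsilon$ for which an arbitrarily small initial error grows to size about $\tau^{1/\varepsilon}$ by time $\tau$. The regularised solutions converge in law, along subsequences, to solutions of the equation. For almost every datum, each such limit remains random when the datum is given. Thus an autonomous Hamiltonian wave equation can be spontaneously stochastic at thermal equilibrium.

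## 1. Introduction

We consider the Cauchy problem
$$
\partial_\tau^2u-\partial_x^2u+\nabla V(u)=0,\qquad (u,\partial_\tau u)|_{\tau=0}=(u_0,u_1),\tag{1.1}
$$
where $x\in\mathbb R$ and $u$ takes values in $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$. The position $u_0$ is a stationary Brownian motion on $\mathbb T^n$, and $u_1$ is an independent white noise. On a bounded interval, the Gibbs measure has density proportional to $\exp(-\int V(u_0)\,dx)$ with respect to this law. It makes sense for every bounded measurable $V$, and even for distributions of slightly negative regularity. We ask how rough $V$ can be before a typical datum ceases to determine the evolution.

The dynamics for such data were constructed by Friedlander [10], McKean and Vaninsky [15] and Zhidkov [19] for forces $\nabla V$ that are at least locally Lipschitz. For less regular vector fields, the Liouville equation can give existence without uniqueness, see Ammari, Farhat and Sohinger [1]. For individual data, a jump in the force already destroys uniqueness [8].

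Rough data can help, just as noise does for ordinary differential equations (Davie [9], Catellier and Gubinelli [7]). Bechtold, Harang and Rana [4] proved such an effect for wave equations with rough characteristic boundary data, and raised the problem of improving their regularity conditions. Their theory requires the convolution of the force with a local time to have more than two derivatives. For Brownian data this excludes distributional forces. For the equation forced by space-time white noise, Butkovsky, Gasteratos and Salins [6] recently obtained strong well-posedness for Hölder forces of exponent above $1/2$.

The opposite behaviour was proposed by Lorenz [13]. An error at an arbitrarily small scale might reach macroscopic size in a time that does not depend on that scale. Regularised solutions may then have a random limit although the equation contains no noise. This is called the real butterfly effect [16], or Eulerian spontaneous stochasticity. Related phenomena are established for particles in prescribed rough velocity fields [5, 12] and for multiscale lattice models [14]. Hess-Childs and Rowan [11] proved pathwise non-uniqueness for Brownian equations with time-dependent drifts of arbitrarily small negative regularity.

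We show that both behaviours occur for (1.1), and that the transition takes place at potentials of regularity zero.

Theorem 2.2 gives well-posedness for every $V\in L^\infty$ and every $n$. The force is then two derivatives below the Lipschitz class. A free wave is the sum of two independent Brownian motions, one in each null variable, and each supplies one derivative. At this regularity all dyadic frequencies contribute equally to the difference of two solutions, and we absorb the resulting logarithm by an Osgood argument. For one-parameter equations this way of treating a critical exponent appears in Davie [9], Athreya, Butkovsky, Lê and Mytnik [3], and Anzeletti, Richard and Tanré [2].

Theorem 2.3 gives spontaneous stochasticity immediately below $L^\infty$, for $n\geqslant10$. We prove that, along a characteristic, the difference $w$ of two solutions behaves like a martingale. Its covariance is nearly isotropic and is generated by $|w|^{2-2\varepsilon}$. In high dimension such a martingale is repelled from the origin, like the two-point motion of the rough flows in [12]. Here the martingale has to be extracted from a deterministic evolution, which we do by the perturbed test function method [17].

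**Structure of the paper.** Section 2 contains the definitions and results, and Section 3 the estimates common to both theorems. Theorem 2.2 is proved in Section 4 and Theorem 2.3 in Section 5. Appendix A proves a Liouville theorem along characteristics.

### 1.1. Notations and definitions

- Constants $C,c>0$ may change from line to line and may depend on $n$. The norm of $L^m(\Omega)$ is $\|\cdot\|_m$, and $m\geqslant2$ throughout.
- For $R=[s,s']\times[t,t']$, we write $|R|$ for its area and $w(R)=w(s',t')-w(s',t)-w(s,t')+w(s,t)$.
- The symbol $\mathsf dw$ denotes an increment of $w$ in one of the two variables. Its *step* is the distance between the two points.
- For $\lambda\geqslant1$, $E_\lambda$ is the space of trigonometric polynomials with spectrum in $\{\lambda/4\leqslant|\xi|\leqslant4\sqrt n\,\lambda\}$, with the supremum norm. By Bernstein's inequalities, $\nabla$ and $\Delta^{-1}$ have norms at most $C\lambda$ and $C\lambda^{-2}$ on $E_\lambda$.
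- Potentials are normalised to have mean zero. We write $V=\sum_{j\geqslant0}V_j$, with $V_j\in E_{2^j}$, for the Littlewood–Paley decomposition. The Besov norm is $\|V\|_{\mathcal C^\alpha}=\sup_j2^{\alpha j}\|V_j\|_\infty$.

## 2. Main results

### 2.1. Definitions of solution

Fix $T>0$ and put $s=(T+\tau+x)/2$ and $t=(T+\tau-x)/2$. The wave operator becomes $\partial_s\partial_t$, and the triangle $\{\tau\geqslant0,\ |x|+\tau\leqslant T\}$ becomes
$$
D=\{(s,t)\in S:s+t\geqslant T\},\qquad S=[0,T]^2 .
$$
We call $s+t-T$ the *time* of $(s,t)$. By d'Alembert's formula, the free wave with datum $(u_0,u_1)$ is
$$
z(s,t)=z_0+X_s+Y_t .
$$
Here $z_0$ is uniform on $\mathbb T^n$, $X$ and $Y$ are standard Brownian motions in $\mathbb R^n$, and the three are independent. A field on $S$ is *adapted* if it is adapted to the completion of $\mathcal F_{s,t}=\sigma(z_0,X|_{[0,s]},Y|_{[0,t]})$.

For smooth $V$, the classical solution is $u=z+K$, where $K$ is $\mathbb R^n$-valued, vanishes outside $D$, and satisfies
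$$
K(R)=-\iint_{R\cap D}\nabla V(u)\qquad\text{for all rectangles }R\subset S.
$$
The field $K$ is $C^1$ and adapted. Its value at a point depends only on the datum on the base of the backward light cone. For rough $V$ we define solutions by approximation, as in [2, 3].

**Definition 2.1.** Let $V\in\mathcal C^{-1/4}$. A *solution* is a field $u=z+K$, on a probability space carrying the datum, with the following properties. The field $K$ is continuous and vanishes outside $D$. For every $R$ and every sequence of smooth potentials $U^k\to V$ in $\mathcal C^{-1/2}$,
$$
K(R)=-\lim_{k\to\infty}\iint_{R\cap D}\nabla U^k(u)\quad\text{in probability.}
$$
The solution is *strong* if $K$ is adapted. It is *regular* if, for some $\kappa$, all $m$ and all $R=I\times J$,
$$
\|K(R)\|_m\leqslant\kappa\sqrt m\,|R|^{1/2}\min(|I|,|J|)^{1/2}.\tag{2.1}
$$

For $y\in\mathbb R^n$, we denote by $u^y=z+y+K^y$ the solution with datum $(u_0+y,u_1)$. The difference $u^y-u$ means $y+K^y-K\in\mathbb R^n$.

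### 2.2. Determinism and its failure

**Theorem 2.2.** *Let $n\geqslant1$ and $T,M>0$. There exist $C,\theta>0$ such that the following holds for all measurable potentials $V,\tilde V$ bounded by $M$.*

*(a) Equation (1.1) has a unique regular strong solution $u=z+K_V$.*

*(b) We have*
$$
\mathbb E\sup_D|K_V-K_{\tilde V}|\leqslant C\|V-\tilde V\|_{\mathcal C^{-1/2}}^\theta .
$$
*In particular, if uniformly bounded smooth potentials converge to $V$ as distributions, their classical solutions converge to $u$ in probability, uniformly on $D$.*

*(c) For $|y|\leqslant1$, we have $\mathbb E\sup_D|u^y-u|\leqslant C|y|^{\theta/2}$.*

In the next theorem, $V^N$ is the Fourier truncation of $V$ to $|\xi|_\infty<2^{N+1}$, and $u_N=z+K_N$ is the classical solution with potential $V^N$.

**Theorem 2.3.** *Let $n\geqslant10$ and let $\varepsilon>0$ be small enough. There exist $V\in\mathcal C^{-\varepsilon}$ and $C,a>0$ with the following properties.*

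*(a) If $0<\tau\leqslant1$, $0<|y|\leqslant\tau^{1/\varepsilon}$ and $2^N\geqslant|y|^{-2}$, then for every $x$,*
$$
\mathbb P\Big(\tau^{1/\varepsilon+\varepsilon}\leqslant|u_N^y(\tau,x)-u_N(\tau,x)|\leqslant\tau^{1/\varepsilon-\varepsilon}\Big)\geqslant1-C\tau^a .
$$

*(b) Take $T=1$. The laws of $(z,K_N)$ are tight for uniform convergence, and every limit point $(z,K)$ is a solution of (1.1).*

*(c) For every such limit point, the following holds for almost every datum. For all large $k$, the conditional law given $z$ of the value of $K$ at $(\tau,x)=(2^{-k},0)$ is not a Dirac mass. In particular, no subsequence of $(u_N)$ converges in probability.*

**Remark 2.4.** The bounds in (a) do not depend on the size of the initial error $y$. Together, the two theorems identify zero as the critical Besov exponent of the potential when $n\geqslant10$. We do not decide whether Theorem 2.2 is optimal when $n<10$.

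### 2.3. Organisation of the proofs

Both proofs use Corollary 3.3, which gains two derivatives by averaging, and Proposition 3.4, which compares the solution along a characteristic with Brownian motion. Theorem 2.2 follows from the stability estimate in Proposition 4.2.

For Theorem 2.3, Lemma 5.2 shows that up to time $T$ only the frequencies near $T^{-1/\varepsilon}$ affect the difference of two solutions. Proposition 5.3 is an approximate Itô formula for their contribution. We apply it to a Lyapunov function and iterate over dyadic values of $T$.

## 3. Averaging along Brownian waves

**Lemma 3.1.** *Let $B$ be a Brownian motion in some filtration. Let $(\Phi_t)_{t\in J}$ be a continuous adapted process with values in $E_\lambda$. Then*
$$
\Big\|\int_J\Phi_t(B_t)\,dt\Big\|_m\leqslant C\sqrt m\,\lambda^{-1}|J|^{1/2}\sup_t\|\Phi_t\|_m+C|J|\sup_{|t-t'|\leqslant\lambda^{-2}}\|\Phi_t-\Phi_{t'}\|_m .
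$$

*Proof.* The claim is trivial if $|J|\leqslant\lambda^{-2}$. Otherwise let $t_i=\min J+i\lambda^{-2}$, let $\bar t$ be the largest $t_i\leqslant t$, and put $\Psi=2\Delta^{-1}\Phi$. For $[p,q]\subset J$, Itô's formula gives
$$
\begin{aligned}
\int_p^q\Phi_t(B_t)\,dt={}&\int_p^q(\Phi_t-\Phi_{\bar t})(B_t)\,dt-\sum_{p<t_i\leqslant q}(\Psi_{t_i}-\Psi_{t_{i-1}})(B_{t_i})\\
&+\Psi_{\bar q}(B_q)-\Psi_{\bar p}(B_p)-\int_p^q\nabla\Psi_{\bar t}(B_t)\cdot dB_t .
\end{aligned}\tag{3.1}
$$
The sum has at most $\lambda^2|J|$ terms, so the first line is bounded by the second term of the claim. The second line is bounded by the first term, by the Burkholder–Davis–Gundy inequality. ∎

**Lemma 3.2.** *Let $R=I\times J\subset S$ have sides at most $\ell$, and let $\Phi$ be a continuous adapted $E_\lambda$-valued field on $R$. Let $A_0,A_1,A_2$ be the suprema of $\|\Phi\|_m$, $\|\mathsf d\Phi\|_m$ and $\|\Phi(R')\|_m$, where the steps and the sides of $R'\subset R$ are at most $\lambda^{-2}$. Put $A=A_0+\lambda\ell^{1/2}A_1+\lambda^2\ell A_2$. Then*
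$$
\Big\|\iint_{R\cap D}\Phi_{s,t}(X_s+Y_t)\,ds\,dt\Big\|_m\leqslant Cm\,\lambda^{-2}|R|^{1/2}A .
$$

*Proof.* Apply Lemma 3.1 to $Y$ in the filtration $(\mathcal F_{T,t})$. For intervals $J'\subset J$ and $s,s',s''\in I$ with $|s'-s''|\leqslant\lambda^{-2}$, we get
$$
\Big\|\int_{J'}\Phi_{s',t}(X_s+Y_t)\,dt\Big\|_m\leqslant C\sqrt m\,\lambda^{-1}|J|^{1/2}A,\tag{3.2}
$$
$$
\Big\|\int_{J'}(\Phi_{s',t}-\Phi_{s'',t})(X_s+Y_t)\,dt\Big\|_m\leqslant C\sqrt m\,\lambda^{-2}\ell^{-1/2}|J|^{1/2}A.\tag{3.3}
$$
The same bounds hold for $\Psi=2\Delta^{-1}\Phi$ and $\nabla\Psi$, with additional factors $\lambda^{-2}$ and $\lambda^{-1}$.

If $|I|\leqslant\lambda^{-2}$, integrate (3.2) in $s$. Otherwise, for each $t$, write (3.1) in the variable $s$ on $I\cap[T-t,T]$, using the grid of $I$. Then integrate in $t$. For fixed $s$, the range of $t$ is an interval. There are four kinds of terms.

- The first line of (3.1) contributes at most $C|I|$ times the bound (3.3).
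- The boundary terms on the vertical sides of $R$ contribute at most $C\lambda^{-2}$ times the bound (3.2).
- The boundary term on $s+t=T$ contributes at most $C\lambda^{-2}A_0\min(|I|,|J|)$.
- By stochastic Fubini and Burkholder–Davis–Gundy in $(\mathcal F_{s,T})$, the stochastic integral contributes at most $C\sqrt m\,|I|^{1/2}\lambda^{-1}$ times the bound (3.2).

Since $\lambda^{-2}\leqslant|I|\leqslant\ell$, each contribution satisfies the claim. ∎

For a square $Q\subset S$ of side $\ell$, let $\|w\|_{Q,m}$ be the supremum of
$$
\|w(s,t)\|_m,\qquad(\ell/h)^{1/2}\|\mathsf dw\|_m,\qquad\ell|R'|^{-1/2}\|w(R')\|_m
$$
over all points, increments of step $h$, and rectangles in $Q$.

**Corollary 3.3.** *Let $w$ and $K$ be continuous adapted fields, with $w$ scalar. For $g\in E_\lambda$ and $R\subset Q$,*
$$
\Big\|\iint_{R\cap D}w\,g(z+K)\Big\|_m\leqslant Cm\,\lambda^{-2}|R|^{1/2}\|g\|_\infty\sup_{\omega,\zeta}\|\omega\zeta\|_m .
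$$
*Here $\omega$ ranges over a family of random variables with $\|\omega\|_p\leqslant\|w\|_{Q,p}$ for all $p$. The variable $\zeta$ is of the form $1$, $\zeta_1$, $\zeta_1\zeta_1'$ or $\zeta_2$, where*
$$
\zeta_1,\zeta_1'\text{ are of the form }\ell^{1/2}\lambda^2|\mathsf dK|,\qquad\zeta_2=\ell\lambda^3|K(R')|,
$$
*with steps and sides at most $\lambda^{-2}$.*

*Proof.* Apply Lemma 3.2 to $\Phi=w\,g(z_0+K+\cdot)$. Let $\omega$ range over $|w|$, $\lambda\ell^{1/2}|\mathsf dw|$ and $\lambda^2\ell|w(R')|$. The bound on $A$ follows from the product rule for increments and from
$$
|g(v_1)-g(v_2)-g(v_3)+g(v_4)|\leqslant\|\nabla g\|_\infty|v_1-v_2-v_3+v_4|+\|\nabla^2g\|_\infty|v_1-v_2||v_1-v_3|.\qquad∎
$$

The next result uses the Hamiltonian structure. It is proved in Appendix A.

**Proposition 3.4.** *Let $u$ be the classical solution for a smooth potential $U$ with $\|U\|_{\mathcal C^{-1/2}}\leqslant M$, and let $T\leqslant T_1$. Let $\varpi$ be the restriction of $u$ to a horizontal or vertical segment in $D$, and let $B$ be a stationary Brownian motion on $\mathbb T^n$ of the same duration. For every measurable $F\geqslant0$,*
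$$
\mathbb EF(\varpi)\leqslant C(M,T_1)\,\|F(B)\|_2 .
$$

## 4. Existence and uniqueness for bounded potentials

Constants in this section may depend on $T$, $M$ and $\kappa$.

Davie [9, Proposition 2.1] proved that, for Borel $g$ with $|g|\leqslant1$, even $p$ and $v\in\mathbb R^n$,
$$
\mathbb E\Big(\int_0^1[g(B_t+v)-g(B_t)]\,dt\Big)^p\leqslant C^p(p/2)!\,|v|^p .
$$
Letting $v\to0$ and rescaling gives $\|\int_J\nabla U(B_t)\,dt\|_m\leqslant C\sqrt m\,|J|^{1/2}\|U\|_\infty$ for smooth $U$. By Proposition 3.4, the same bound holds along characteristics of the classical solution. We integrate it in the other variable. It follows that *classical solutions with $\|U\|_\infty\leqslant M$ satisfy (2.1) with $\kappa=\kappa(n,T,M)$.*

**Lemma 4.1.** *Let $K$ be continuous and adapted, vanish outside $D$, and satisfy (2.1). If $Q$ has side $\ell\leqslant1$, then for $R\subset Q$, $g\in E_\lambda$ and continuous adapted $w$,*
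$$
\Big\|\iint_{R\cap D}w\,g(z+K)\Big\|_2\leqslant C\lambda^{-2}|R|^{1/2}\|g\|_\infty\big(\|w\|_{Q,2}+e^{-1/\ell}\|w\|_{Q,4}\big).\tag{4.1}
$$
*Moreover, for every $R\subset S$ and smooth $U$,*
$$
\Big\|\iint_{R\cap D}\nabla U(z+K)\Big\|_2\leqslant C|R|^{1/2}\sum_j2^{-j}\|U_j\|_\infty\leqslant C|R|^{1/2}\|U\|_{\mathcal C^{-1/2}} .\tag{4.2}
$$

*Proof.* Since $K$ vanishes on the axes, each $\mathsf dK$ is a rectangular increment. By (2.1), the variables of Corollary 3.3 satisfy $\|\zeta\|_p\leqslant C(1+\ell p)$. Taking $p=8/\ell$, we find $C_1$ such that $\mathbb P(\zeta>C_1)\leqslant e^{-8/\ell}$. Hölder's inequality then gives
$$
\|\omega\zeta\|_2\leqslant C_1\|\omega\|_2+\|\omega\|_4\|\zeta\|_8\,e^{-1/\ell},
$$
which proves (4.1). For (4.2), apply Corollary 3.3 to each block with $w=1$ and $Q=S$. ∎

**Proposition 4.2.** *Let $z+K$ and $z+\tilde K$ be strong solutions satisfying (2.1), with potentials $V,\tilde V$ bounded by $M$. Put $d=\|V-\tilde V\|_{\mathcal C^{-1/2}}$. Then $\mathbb E\sup_D|K-\tilde K|\leqslant Cd^\theta$ for some $\theta\in(0,1]$ depending only on $n,T,M,\kappa$.*

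*Proof.* Put $w=K-\tilde K$. Divide $S$ into squares of side $\ell=T/L$, with $L$ a large integer.

*Step 1: one square.* For $j<k$, write
$$
\nabla V_j(z+K)-\nabla V_j(z+\tilde K)=\int_0^1\nabla^2V_j(z+\tilde K+rw)\,w\,dr .
$$
The field $\tilde K+rw$ satisfies (2.1), and $\|\nabla^2V_j\|_\infty\leqslant C4^j$. We apply (4.1) to these blocks, and (4.2) to the blocks $j\geqslant k$ and to $V-\tilde V$. Since $\|w\|_{Q,4}\leqslant C$, we obtain for $R\subset Q$
$$
|R|^{-1/2}\|w(R)\|_2\leqslant C\big(k\|w\|_{Q,2}+ke^{-1/\ell}+2^{-k}+d\big).
$$
Let $Q'$ and $Q''$ be the left and lower neighbours of $Q$, with norm zero if they lie outside $S$. The field $w$ is recovered from its rectangular increments and its values on the left and lower sides of $Q$. Therefore
$$
\|w\|_{Q,2}\leqslant2\|w\|_{Q',2}+2\|w\|_{Q'',2}+\ell\sup_{R\subset Q}|R|^{-1/2}\|w(R)\|_2 .
$$
Choose $k=\lfloor c/\ell\rfloor$ with $c$ small. The term $C\ell k\|w\|_{Q,2}$ is absorbed, and
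$$
\|w\|_{Q,2}\leqslant4\|w\|_{Q',2}+4\|w\|_{Q'',2}+C(2^{-c/\ell}+d).\tag{4.3}
$$

*Step 2: iteration.* Let $\mathcal E(\tau)$ be the supremum of $|R|^{-1/2}\|w(R)\|_2$ over rectangles whose upper right corner has time at most $\tau$. Then $\mathcal E$ is bounded and $\mathcal E(0)=0$. Grid squares whose upper right corner has time at most $\tau$ satisfy $\|w\|_{Q,2}\leqslant C\mathcal E(\tau)$.

We apply (4.3) across at most $\eta/\ell+3$ further diagonal layers, and cut an arbitrary rectangle along the grid. This gives
$$
\mathcal E(\tau+\eta)\leqslant C\ell^{-2}\,8^{\eta/\ell}\big(\mathcal E(\tau)+d+2^{-c/\ell}\big).
$$
For $\eta=c/12$, the prefactor is at most $C2^{c/(2\ell)}$. Optimising over $L$ yields
$$
\mathcal E(\tau+\eta)\leqslant C(\mathcal E(\tau)+d)^{1/2}.
$$
After finitely many steps, $\mathcal E(T)\leqslant Cd^{\theta'}$ for some $\theta'\in(0,1]$.

By (2.1) and Kolmogorov's criterion, the $1/2$-Hölder norm of $w$ has bounded expectation. A grid of mesh $h$ therefore gives $\mathbb E\sup|w|\leqslant C(h^{1/2}+h^{-2}d^{\theta'})$. We optimise over $h$. ∎

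*Proof of Theorem 2.2.* Uniqueness is the case $d=0$ of Proposition 4.2.

For existence, mollify $V$. The classical solutions $z+K^k$, with potentials $U^k$, satisfy (2.1) uniformly and form a Cauchy sequence by Proposition 4.2. Their limit $u=z+K$ is adapted, and it satisfies (2.1) by Fatou's lemma. For a fixed smooth $U$, apply (4.2) to $U^k-U$ and $K^k$, and let $k\to\infty$. We obtain
$$
\Big\|K(R)+\iint_{R\cap D}\nabla U(u)\Big\|_2\leqslant C\|V-U\|_{\mathcal C^{-1/2}} .\tag{4.4}
$$
Thus $u$ is a solution, which proves (a).

The estimate in (b) is Proposition 4.2. On the torus, a bounded sequence that converges as distributions also converges in $\mathcal C^{-1/2}$, which gives the second claim of (b).

Finally, $u^y-y$ is the solution with potential $V(\cdot+y)$, and $\|V(\cdot+y)-V\|_{\mathcal C^{-1/2}}\leqslant C|y|^{1/2}$. This proves (c). ∎

## 5. Spontaneous stochasticity below the threshold

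Constants in this section may depend on $n$ and $\varepsilon$, but not on $T$, $N$ or $y$.

### 5.1. The potential

Fix $\beta=1/100$ and assume $2\varepsilon\leqslant\beta$. For $j\geqslant0$ put
$$
\lambda_j=2^j,\qquad M_j=2^{\lfloor\beta j\rfloor},\qquad p_{j,l}=\lambda_j(1+l/M_j)\quad(0\leqslant l<M_j).
$$
Let $r_l\in\{\pm1\}$ be the Rudin–Shapiro signs. They satisfy $|\sum_{l<M}r_le^{il\vartheta}|\leqslant\sqrt{2M}$ for all $\vartheta$ whenever $M$ is a power of two [18]. Define
$$
P_j(v)=\frac{\lambda_j^\varepsilon}{\sqrt{M_j}}\sum_{\mathbf e\in\{\pm1\}^n}\sum_{l<M_j}r_l\,e^{ip_{j,l}\,\mathbf e\cdot v},\qquad V=\sum_{j\geqslant0}P_j .
$$
Each $P_j$ is real, belongs to $E_{\lambda_j}$, and satisfies $\|P_j\|_\infty\leqslant C\lambda_j^\varepsilon$. Hence $V\in\mathcal C^{-\varepsilon}$. The truncations $V^N=\sum_{j\leqslant N}P_j$ converge to $V$ in $\mathcal C^{-1/2}$.

Write $V=\sum_{\xi\in\Xi}c_\xi e^{i\xi\cdot v}$. Then $c_\xi=c_{-\xi}\in\mathbb R$, and for distinct $\xi,\eta\in\Xi$,
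$$
c_\xi^2\leqslant C|\xi|^{2\varepsilon-\beta},\qquad|\xi-\eta|\geqslant c\max(|\xi|,|\eta|)^{1-\beta},\qquad\#\{\xi\in\Xi:|\xi|\leqslant\mu\}\leqslant C\mu^\beta .\tag{5.1}
$$

We drop the index $N$, and write $u=z+K$, $\tilde u=u^y=z+y+\tilde K$ and $w=\tilde u-u$. The two solutions have the same law, so estimates for $K$ also hold for $\tilde K$. For $T\leqslant1$ put
$$
\Lambda=T^{-1/\varepsilon},\qquad\langle\lambda\rangle=\max(1,\lambda/\Lambda).
$$
Note that $T\lambda^\varepsilon=(\lambda/\Lambda)^\varepsilon$.

### 5.2. A priori estimates

**Lemma 5.1.** *Let $\lambda\geqslant1$. For every $R\subset S$ and $g\in E_\lambda$,*
$$
\Big\|\iint_{R\cap D}g(u)\Big\|_m\leqslant C_m\lambda^{-2}\langle\lambda\rangle^{4\varepsilon}\|g\|_\infty|R|^{1/2}.\tag{5.2}
$$
*If the shorter side of $R$ is at most $\lambda^{-2}$, then*
$$
\|K(R)\|_m\leqslant Cm\,\lambda^{\varepsilon-1}\langle\lambda\rangle^\varepsilon|R|^{1/2}.\tag{5.3}
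$$

*Proof.* Let $\kappa$ be the best constant $C$ in (5.3), over all $m,\lambda,R$. It is finite because $\nabla V^N$ is bounded. In Corollary 3.3 with $Q=S$, we have
$$
\|\zeta_1\|_m,\ \|\zeta_2\|_m\leqslant\kappa m\langle\lambda\rangle^{2\varepsilon}.\tag{5.4}
$$
This gives (5.2) with $C_m=Cm^3(1+\kappa)^2$. It remains to bound $\kappa$.

Write $K=\sum_{j\leqslant N}K^{(j)}$, where $K^{(j)}(R)=-\iint_{R\cap D}\nabla P_j(u)$. Suppose that the shorter side of $R$ is at most $\lambda^{-2}$. We have two bounds:
$$
\frac{\|K^{(j)}(R)\|_m}{|R|^{1/2}}\leqslant C\sqrt m\,\lambda_j^\varepsilon\lambda^{-1},\qquad
\frac{\|K^{(j)}(R)\|_m}{|R|^{1/2}}\leqslant Cm^3(1+\kappa)^2\lambda_j^{\varepsilon-1}\langle\lambda_j\rangle^{4\varepsilon}.
$$
The first comes from Proposition 3.4 and Lemma 3.1, applied along the longer side. The second is (5.2).

For $\lambda_j\leqslant\lambda$ we use the first bound. For $\lambda_j>\lambda$ we use their geometric mean with weights $4/5$ and $1/5$, which is at most
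$$
Cm(1+\kappa)^{2/5}\lambda^{\varepsilon-1}\langle\lambda\rangle^\varepsilon(\lambda/\lambda_j)^{1/5-2\varepsilon}.
$$
Summing over $j$ gives $\kappa\leqslant C(1+\kappa)^{2/5}$, so $\kappa\leqslant C$. ∎

In particular, for increments of step $h$,
$$
\|K(I\times J)\|_m\leqslant C_m\min\big(|I|^{1-\varepsilon}|J|^{1/2},\,|I|^{1/2}|J|^{1-\varepsilon}\big),\qquad\|\mathsf dK\|_m\leqslant C_mh^{1-\varepsilon}.\tag{5.5}
$$

From now on we assume
$$
|y|\leqslant\Lambda^{-1},\qquad2^N\geqslant\Lambda/T.\tag{5.6}
$$
Let $\mathcal J=\{j:T\Lambda\leqslant\lambda_j\leqslant\Lambda/T\}$, and let $\mathcal M$ be the set of frequencies of the $P_j$ with $j\in\mathcal J$. Put
$$
w_j=\tilde K^{(j)}-K^{(j)},\qquad W_s=y+\sum_{j\in\mathcal J}w_j(s,T),\qquad0\leqslant s\leqslant T .
$$

**Lemma 5.2.** *We have $\|w\|_{S,m}\leqslant C_m\Lambda^{-1}T^{-\varepsilon/2}$ and $\|w(s,T)-W_s\|_m\leqslant C_m\Lambda^{-1}T^{\varepsilon/2}$.*

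*Proof.* Since $w_j$ vanishes on the axes, $\|w_j\|_{S,m}=T\sup_R|R|^{-1/2}\|w_j(R)\|_m$. By (5.2),
$$
\|w_j\|_{S,m}\leqslant C_m\lambda_j^{-1}\langle\lambda_j\rangle^{5\varepsilon}.\tag{5.7}
$$
For $\lambda_j\leqslant\Lambda$, write $\nabla P_j(\tilde u)-\nabla P_j(u)=\int_0^1\nabla^2P_j(u+rw)\,w\,dr$. Corollary 3.3, (5.4) and Hölder's inequality give
$$
\|w_j\|_{S,m}\leqslant C_m(\lambda_j/\Lambda)^\varepsilon\|w\|_{S,2m}.\tag{5.8}
$$
Using (5.8) for $\lambda_j\leqslant\Lambda T^{\varepsilon/2}$ and (5.7) otherwise, we get
$$
\|w\|_{S,m}\leqslant C_m\Lambda^{-1}T^{-\varepsilon/2}+C_mT^{\varepsilon^2/2}\|w\|_{S,2m}.
$$
By (5.7), we also have $\|w\|_{S,m}\leqslant C_m$ for every $m$. The first claim follows after $\lceil2/\varepsilon^3\rceil$ iterations. For the second, sum (5.8) over $\lambda_j<T\Lambda$ and (5.7) over $\lambda_j>\Lambda/T$. ∎

### 5.3. Growth of errors: proof of Theorem 2.3

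Put $\gamma=1/\varepsilon+\varepsilon/4$ and $\hat\xi=\xi/|\xi|$. For $v\in\mathbb R^n$ define
$$
\phi_\delta(v)=\Big(1+\frac{|v|^2}{\delta^2}\Big)^{-1/2},\qquad
\Sigma(v)=8\sum_{\xi\in\mathcal M}\frac{c_\xi^2}{|\xi|^2}\,|e^{i\xi\cdot v}-1|^2\,\hat\xi\otimes\hat\xi .
$$
The next two results are proved in Section 5.4.

**Proposition 5.3.** *Let $\varepsilon$ be small enough and assume (5.6). For $(T/2)^\gamma\leqslant\delta\leqslant T^\gamma$ and $0\leqslant s_0\leqslant s_1\leqslant T$,*
$$
\Big|\mathbb E\phi_\delta(W_{s_1})-\mathbb E\phi_\delta(W_{s_0})-\mathbb E\int_{s_0}^{s_1}\!\!\int_{T-s}^T\nabla^2\phi_\delta(W_s):\Sigma(w(s,t))\,dt\,ds\Big|\leqslant CT .
$$

**Lemma 5.4.** *Let $n\geqslant10$, $\varepsilon\leqslant\varepsilon_0(n)$ and $T\leqslant T_0(\varepsilon)$. If $|v|\leqslant T^{-1/2}\Lambda^{-1}$, then*
$$
\operatorname{tr}\Sigma(v)-3\|\Sigma(v)\|_{\rm op}\geqslant c\,|v|^{2-2\varepsilon}\,\mathbf 1_{\{|v|\geqslant T/\Lambda\}}.
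$$

*Proof of Theorem 2.3(a).* By enlarging $C$, we may assume that all times are small. The field $w$ is stationary in $x$. Hence $\mathbb E\phi_\delta(w)$ depends only on the time $\tau$ of the point, and we denote it by $q(\tau,\delta)$. The point $(s,T)$ has time $s$. Put
$$
a=\varepsilon^2/14,\qquad H=T^{-a},\qquad\mathcal A=\{v:\delta/H\leqslant|v|\leqslant H\delta\},\qquad O(s,t)=\int_{T-s}^t\mathbf 1_{\mathcal A}(w(s,t'))\,dt' .
$$

*Step 1: a Lyapunov inequality.* Direct differentiation gives
$$
\nabla^2\phi_\delta:\Sigma\leqslant-\delta^{-2}\phi_\delta^3\,\big(\operatorname{tr}\Sigma-3\|\Sigma\|_{\rm op}\big).
$$
By Lemma 5.2, the event $|w(s,t)|>T^{-1/2}\Lambda^{-1}$ has probability smaller than any power of $T$. Since $\delta^{-2}\|\Sigma\|_{\rm op}\leqslant CT^{-5}$ everywhere, this event contributes at most $CT$ in Proposition 5.3. Lemma 5.2 also gives $|\mathbb E\phi_\delta(W_s)-q(s,\delta)|\leqslant CT^{\varepsilon/4}$. By Lemma 5.4, we conclude that
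$$
q(s_1,\delta)+c\,\delta^{-2\varepsilon}H^{-2}\,\mathbb E\int_{s_0}^{s_1}\phi_\delta(W_s)^3\,O(s,T)\,ds\leqslant q(s_0,\delta)+CT^{\varepsilon/4}.\tag{5.9}
$$

*Step 2: errors of size comparable to $\delta$ are rare.* We claim that
$$
\frac1T\int_0^T\mathbb P(w(s,T)\in\mathcal A)\,ds\leqslant CT^a .\tag{5.10}
$$
By Lemma 5.2, we may discard the event $|W_s-w(s,T)|>\delta$. On its complement, $w(s,T)\in\mathcal A$ implies $\phi_\delta(W_s)\geqslant c/H$.

First consider the event $O(s,T)\geqslant T/H$. Since $\delta^{-2\varepsilon}\geqslant T^{-2-\varepsilon^2/2}$ and $q\leqslant1$, inequality (5.9) bounds its contribution to (5.10) by $CH^6T^{\varepsilon^2/2}=CT^a$.

For the event $O(s,T)<T/H$, stationarity in $x$ lets us replace the point $(s,T)$ by $(T,s)$, which has the same time. By the definition of $O$,
$$
\int_0^T\mathbf 1_{\{w(T,t)\in\mathcal A,\ O(T,t)<T/H\}}\,dt\leqslant T/H .
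$$
This proves (5.10).

*Step 3: doubling the time.* Take $\delta=(T/2)^\gamma$ and $\delta'=T^\gamma$. By (5.10), there is $s\in[T/2,T]$ with $\mathbb P(w(s,T)\in\mathcal A)\leqslant CT^a$. Since $\phi_{\delta'}-\phi_\delta\leqslant\mathbf 1_{\mathcal A}+C/H$, we get $q(s,\delta')\leqslant q(s,\delta)+CT^a$. We apply (5.9) on $[T/2,s]$ with $\delta$, and on $[s,T]$ with $\delta'$. This gives
$$
q(T,T^\gamma)\leqslant q\big(T/2,(T/2)^\gamma\big)+CT^a .\tag{5.11}
$$

*Step 4: conclusion.* Let $T_*$ be the smallest number of the form $2^{-k}\tau$, $k\geqslant0$, with $|y|\leqslant T_*^{1/\varepsilon}$. Since $2^N\geqslant|y|^{-2}$, condition (5.6) holds for all $T\in[T_*,\tau]$. We have $w=y$ at time zero and $|y|>(T_*/2)^{1/\varepsilon}$. Hence (5.9) gives
$$
q(T_*,T_*^\gamma)\leqslant T_*^\gamma/|y|+CT_*^{\varepsilon/4}\leqslant CT_*^{\varepsilon/4}.
$$
Summing (5.11) over the dyadic times between $T_*$ and $\tau$ yields $q(\tau,\tau^\gamma)\leqslant C\tau^a$. At any point of time $\tau$, we therefore have $\mathbb P(|w|\leqslant\tau^\gamma)\leqslant C\tau^a$. This is the lower bound in (a). The upper bound follows from Lemma 5.2 with $T=\tau$ and Markov's inequality. ∎

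*Proof of Theorem 2.3(b) and (c).* Take $T=1$. Tightness follows from (5.5) and Kolmogorov's criterion. Summing (5.2) over dyadic blocks gives
$$
\Big\|\iint_{R\cap D}\nabla U(u_N)\Big\|_2\leqslant C\|U\|_{\mathcal C^{-1/2}}
$$
for all smooth $U$, uniformly in $N$. We apply this to $V^N-U$. By Fatou's lemma, every limit point satisfies (4.4) and is therefore a solution.

Fix a convergent subsequence and a time $\tau\leqslant1$. Let $G$ be the set of $z$ for which the limiting conditional law of $K$ at $(\tau,x)=(\tau,0)$ is a Dirac mass, located at $k(z)$. Put $k=0$ outside $G$.

The law of $z$ does not depend on $N$, so we can approximate $\mathbf 1_G$ and $k$ by continuous functions with an error that is uniform in $N$. It follows that the value of $K_N$ at this point converges to $k(z)$ in probability on $G$. Consequently,
$$
u_N^y(\tau,0)-u_N(\tau,0)\longrightarrow y+k(z+y)-k(z)\quad\text{in probability on }G\cap(G-y).
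$$
Translations of the uniform variable $z_0$ act continuously in probability. As $y\to0$, the right-hand side therefore tends to zero in probability, and $\mathbb P(G\cap(G-y))\to\mathbb P(G)$. Part (a) now forces $\mathbb P(G)\leqslant C\tau^a$. The Borel–Cantelli lemma along $\tau=2^{-k}$ proves (c). ∎

### 5.4. Intermediate results: proofs of Lemma 5.4 and Proposition 5.3

*Proof of Lemma 5.4.* Let $r=|v|>0$. Let $\lambda_+$ be the largest $\lambda_j\leqslant1/r$ with $j\in\mathcal J$, and put $L=\sum_{j\in\mathcal J,\,\lambda_j\leqslant\lambda_+}\lambda_j^{2\varepsilon}$. For small $T$ this sum has more than $1/\varepsilon$ terms, so $L\geqslant\lambda_+^{2\varepsilon}/(4\varepsilon)$. We have
$$
\Sigma(v)=\frac8{n^2}\sum_{\mathbf e}\mathbf e\otimes\mathbf e\sum_{j\in\mathcal J}\frac{\lambda_j^{2\varepsilon}}{M_j}\sum_{l<M_j}\frac{|e^{ip_{j,l}\mathbf e\cdot v}-1|^2}{p_{j,l}^2}.
$$
For $\lambda_j\leqslant\lambda_+$, the last fraction is $(\mathbf e\cdot v)^2+O(\lambda_j^2r^4)$. For larger $\lambda_j$, it is at most $4\lambda_j^{-2}$. The total error is $O(\lambda_+^{2\varepsilon}r^2)$, with a constant depending only on $n$. Thus
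$$
\Sigma(v)=\frac{2^{n+3}}{n^2}\,Lr^2\big(\mathsf A+O_n(\varepsilon)\big),\qquad\mathsf A=2^{-n}\sum_{\mathbf e}(\mathbf e\cdot v/r)^2\,\mathbf e\otimes\mathbf e .
$$
The trace of $\mathsf A$ is $n$. A Rademacher sum of variance one has fourth moment at most $3$, so $\|\mathsf A\|_{\rm op}\leqslant3$ by Cauchy–Schwarz. Hence $\operatorname{tr}\mathsf A-3\|\mathsf A\|_{\rm op}\geqslant1$ for $n\geqslant10$. Finally, if $r\geqslant T/\Lambda$, then $\lambda_+\geqslant1/(2r)$ and $L\geqslant cr^{-2\varepsilon}$. ∎

We turn to Proposition 5.3. Write $A\preceq A'$ if $A\leqslant CT^{-C_0}A'$, where the exponent $C_0$ is an *absolute* constant. For $\xi\in\mathcal M$,
$$
\Lambda\preceq|\xi|\preceq\Lambda,\qquad\delta^{-1}\preceq\Lambda,\qquad c_\xi^2\preceq\Lambda^{-\beta},\qquad\#\mathcal M\preceq\Lambda^\beta .
$$
It suffices to show that the error is $\preceq\Lambda^{-\beta/2}=T^{\beta/(2\varepsilon)}$, since this is at most $CT$ for small $\varepsilon$.

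**Oscillatory integrals.** Call a continuous adapted process $f$, on an interval of length at most one, *$\mu$-slow with constant $A$* if for all $m$,
$$
\|f_t\|_m\leqslant C_mA,\qquad\|f_t-f_{t'}\|_m\leqslant C_mA\big(|t-t'|^{1/2}+\mu|t-t'|^{1-\varepsilon}\big).
$$
Products of slow processes are slow. By (5.5), $e^{i\xi\cdot K}$ is $|\xi|$-slow with constant $1$ in each variable.

Let $\xi\in\mathcal M$ and $\eta\in\Xi\cup\{0\}$, with $\eta\neq-\xi$, and put $\mu=\max(|\xi|,|\eta|)$. Lemma 3.1 and (5.1) give, for $\mu$-slow $f$,
$$
\Big\|\int f_t\,e^{i(\xi+\eta)\cdot B_t}dt\Big\|_m\leqslant C_mA\mu^{-1+3\beta}.\tag{5.12}
$$

Next, let $Z_\xi=\int f_\xi(t)e^{i\xi\cdot B_t}\,\hat\xi\cdot dB_t$ for $\xi\in\mathcal M$, where $f_\xi$ is $|\xi|$-slow with constant $1$. Itô's isometry and (5.12) give $|\mathbb EZ_\xi\overline{Z_\eta}|\preceq\Lambda^{-1+3\beta}$ for $\xi\neq\eta$. Therefore, for deterministic coefficients $\alpha_\xi$,
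$$
\Big\|\sum_{\xi\in\mathcal M}\alpha_\xi Z_\xi\Big\|_2\preceq\Lambda^{\beta/2}\max_\xi|\alpha_\xi| .\tag{5.13}
$$

**Amplitudes.** For $(s,t)\in D$, define
$$
(\mathcal T_\xi f)(s,t)=|\xi|\int_{T-s}^tf(s,t')\,e^{i\xi\cdot(u(s,t')-X_s)}dt',\qquad\Gamma_\xi=\mathcal T_\xi1,\qquad\Theta_{\xi,\eta}=\mathcal T_\xi\Gamma_\eta .
$$
A tilde denotes the same objects built from $\tilde u$. With $\eta$ ranging over the frequencies of $V^N$, differentiation gives
$$
\partial_sK=-i\sum_\eta c_\eta\,\hat\eta\,\Gamma_\eta\,e^{i\eta\cdot X_s},\tag{5.14}
$$
$$
e^{i\xi\cdot X_s}\partial_s\Gamma_\xi=|\xi|\,e^{i\xi\cdot z(s,T-s)}+|\xi|\sum_\eta c_\eta(\hat\xi\cdot\hat\eta)\,\Theta_{\xi,\eta}\,e^{i(\xi+\eta)\cdot X_s}.\tag{5.15}
$$

**Lemma 5.5.** *Let $\xi,\eta\in\Xi$ with $|\xi|,|\eta|\leqslant\mu$. As functions of $s$, the fields $\Gamma_\xi$ and $\Theta_{\xi,\eta}$ are $\mu$-slow, with constants $\mu^{2\varepsilon}$ and $\mu^{4\varepsilon}$ respectively.*

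*Proof.* Call an adapted field $f$ on $D$ *tame with constant $A$* if two conditions hold. First,
$$
\|f(s,t)\|_m\leqslant C_mA,\qquad\|f(s,t)-f(s,t')\|_m\leqslant C_mA|t-t'|^{1/2}.
$$
Second, the same two bounds hold for $f(s+h,\cdot)-f(s,\cdot)$ on $[T-s,T]$, with $A\mu h^{1-\varepsilon}$ in place of $A$. It suffices to show that $\mathcal T_\xi f$ is then tame with constant $A\mu^{2\varepsilon}$.

Consider a step in $t$ of size at most $|\xi|^{-2}$. By (5.5), the field $e^{i\xi\cdot K}$ changes by at most $C_m|\xi|^{-1+2\varepsilon}$ in $L^m$. Its increment between $s$ and $s+h$ has norm at most $C_m|\xi|h^{1-\varepsilon}$, and changes by at most $C_m|\xi|^{2\varepsilon}h^{1-\varepsilon}$.

By the product rule, $fe^{i\xi\cdot K}$ and its $s$-increment have norms at most $C_mA$ and $C_mA\mu h^{1-\varepsilon}$. Over the same step in $t$, each changes by at most $C_m|\xi|^{-1+2\varepsilon}$ times its bound. Lemma 3.1, applied to $Y$ with $\lambda=|\xi|$, now gives the required estimates on $[T-s,T]$. The additional range of integration $[T-s-h,T-s]$ contributes a term independent of $t$, of norm at most $C_mA|\xi|h$. ∎

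*Proof of Proposition 5.3.* Write $\phi=\phi_\delta$, and evaluate all amplitudes at $(s,T)$. As in (5.14),
$$
W_s'=\sum_{\xi\in\mathcal M}b_\xi(s)\,e^{i\xi\cdot X_s},\qquad b_\xi=-ic_\xi\,\hat\xi\,(\tilde\Gamma_\xi-\Gamma_\xi).
$$
In particular $\|W_s'\|_m\preceq\Lambda^\beta$. Hence $\delta\nabla\phi(W)$ and $\delta^2\nabla^2\phi(W)$ are bounded, and are $|\xi|$-slow with constant $\preceq\Lambda^\beta$ for every $\xi\in\mathcal M$.

For a bounded adapted $C^1$ process $\psi$ with bounded derivative, Itô's formula gives
$$
\mathbb E\int_{s_0}^{s_1}\psi\,e^{i\xi\cdot X}ds=\frac2{|\xi|^2}\,\mathbb E\Big(\int_{s_0}^{s_1}\psi'e^{i\xi\cdot X}ds-\big[\psi\,e^{i\xi\cdot X}\big]_{s_0}^{s_1}\Big).
$$
We apply this to $\psi=\nabla\phi(W)\cdot b_\xi$ and sum over $\xi$. The boundary terms add up to $\preceq\Lambda^{-1+\beta}$. Up to this error, $\mathbb E\phi(W_{s_1})-\mathbb E\phi(W_{s_0})$ equals
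$$
\sum_{\xi\in\mathcal M}\frac2{|\xi|^2}\,\mathbb E\int_{s_0}^{s_1}\Big(\sum_{\eta\in\mathcal M}\nabla^2\phi(W)(b_\xi,b_\eta)\,e^{i(\xi+\eta)\cdot X}+\nabla\phi(W)\cdot b_\xi'\,e^{i\xi\cdot X}\Big)ds .\tag{5.16}
$$
We insert (5.15), for both $u$ and $\tilde u$, and treat four groups of terms.

*(i) Terms with $\eta\neq-\xi$.* Put $\mu=\max(|\xi|,|\eta|)$. By Lemma 5.5, the coefficient of $e^{i(\xi+\eta)\cdot X}$ is $\mu$-slow with constant $\preceq\Lambda^\beta\mu^{4\varepsilon}$. By (5.12) and (5.1), these terms add up to
$$
\preceq\Lambda^\beta\sum_{\xi\in\mathcal M}\sum_{\eta\in\Xi}\max(|\xi|,|\eta|)^{-1+3\beta+4\varepsilon}\preceq\Lambda^{-1+6\beta}.
$$

*(ii) Terms from the initial line.* The process $z(s,T-s)=u_0(2s-T)$ is a Brownian motion of variance $2$ in the filtration generated by the datum on $[-T,2s-T]$. By finite speed of propagation, $W$ is adapted to this filtration. Estimate (5.12) with $\eta=0$ bounds the sum of these terms by $\preceq\Lambda^{-1+5\beta}$.

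*(iii) First order terms with $\eta=-\xi$.* Since $\delta\nabla\phi$ is bounded, it suffices to show that, for each $s$,
$$
\mathbb E\Big|\sum_{\xi\in\mathcal M}\frac{c_\xi^2}{\delta|\xi|}\,\hat\xi\,\Theta_{\xi,-\xi}\Big|\preceq\Lambda^{-\beta/2}.\tag{5.17}
$$
The same bound then holds for $\tilde u$, which has the same law. Now
$$
\Theta_{\xi,-\xi}=|\xi|^2\iint_{T-s<t'<t<T}e^{i\xi\cdot(u(s,t)-u(s,t'))}\,dt'dt
$$
depends only on the restriction of $u$ to one characteristic. By Proposition 3.4, we may replace that restriction by a Brownian motion $B$ on $[0,s]$ and estimate the $L^2$ norm.

Put $f_\xi(t)=|\xi|\int_0^te^{-i\xi\cdot B_{t'}}dt'$. This process is slow with constant $1$, by Lemma 3.1. Itô's formula turns $\Theta_{\xi,-\xi}$ into
$$
2s-\frac2{|\xi|}f_\xi(s)e^{i\xi\cdot B_s}+2i\int_0^sf_\xi(t)e^{i\xi\cdot B_t}\,\hat\xi\cdot dB_t .
$$
The term $2s$ cancels in (5.17) between $\xi$ and $-\xi$. The second term contributes $\preceq\Lambda^{-1}$. The third contributes $\preceq\Lambda^{-\beta/2}$, by (5.13).

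*(iv) Second order terms with $\eta=-\xi$.* Since $b_{-\xi}=\overline{b_\xi}$, these terms equal
$$
\mathbb E\int_{s_0}^{s_1}\nabla^2\phi(W_s):\sum_{\xi\in\mathcal M}\frac{2c_\xi^2}{|\xi|^2}\,|\tilde\Gamma_\xi-\Gamma_\xi|^2\,\hat\xi\otimes\hat\xi\;ds .\tag{5.18}
$$
Fix $s$. Itô's formula in $t$, on $[T-s,T]$, gives
$$
e^{i\xi\cdot X_s}\Gamma_\xi=2i\int e^{i\xi\cdot u}\,\hat\xi\cdot dY_t+2i\int e^{i\xi\cdot u}\,\hat\xi\cdot\partial_tK\,dt-\frac2{|\xi|}\big[e^{i\xi\cdot u}\big]_{T-s}^T .
$$
Expand $\partial_tK$ by (5.14) with the roles of $s$ and $t$ exchanged. Its amplitudes are slow in $t$, by the symmetric version of Lemma 5.5. The frequency $\eta=-\xi$ contributes $\preceq|c_\xi|\preceq\Lambda^{-\beta/2}$ in $L^2$. By (5.12), all other frequencies together contribute $\preceq\Lambda^{-1+4\beta}$. Therefore
$$
\mathbb E\Big|\,|\tilde\Gamma_\xi-\Gamma_\xi|^2-4|G_\xi(T)|^2\Big|\preceq\Lambda^{-\beta/2},\qquad G_\xi(t)=\int_{T-s}^t\big(e^{i\xi\cdot\tilde u}-e^{i\xi\cdot u}\big)\,\hat\xi\cdot dY .
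$$
Since $\sum_{\xi\in\mathcal M}c_\xi^2(\delta|\xi|)^{-2}\preceq1$, this substitution changes (5.18) by $\preceq\Lambda^{-\beta/2}$. Finally,
$$
|G_\xi(T)|^2=\int_{T-s}^T|e^{i\xi\cdot w(s,t)}-1|^2\,dt+2\operatorname{Re}\int_{T-s}^T\overline{G_\xi}\,dG_\xi .
$$
The first term produces $\Sigma(w(s,t))$. The stochastic integral has the form $Z_\xi$ with $B=Y$, because $G_\xi$, $e^{i\xi\cdot K}$ and $e^{i\xi\cdot\tilde K}$ are slow. We apply (5.13) to each matrix entry, with coefficients $\preceq\Lambda^{-\beta}$, and use that $\delta^2\nabla^2\phi$ is bounded. The stochastic integrals thus contribute $\preceq\Lambda^{-\beta/2}$ to (5.18). This completes the proof. ∎

## Appendix A. A Liouville theorem along characteristics

**Lemma A.1.** *Let $U$ be smooth, and put $\mathcal W=\exp(-\int_{-T}^TU(u_0)\,dx)$. Let $\varpi$ be the restriction of the classical solution to the two upper sides of $D$, parametrised by $x\in[-T,T]$. For every measurable $F\geqslant0$,*
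$$
\mathbb E[F(\varpi)\mathcal W]\leqslant\mathbb E[F(u_0)\mathcal W].
$$

*Proof.* We may take $F$ bounded and continuous. Condition on $u_0(-T)$ and lift all fields to $\mathbb R^n$. Constants in this proof may depend on $U$.

Consider the lattice of mesh $h=T/L$ in $S$. Let $\pi_0$ be the path from $(0,T)$ to $(T,0)$ that moves alternately right and down. Set $u^h=z$ on and below $\pi_0$. On each cell above $\pi_0$, let $v^-$ and $v^+$ be the values of $u^h$ at the lower left and upper right corners, and let $\bar v$ be the average of the other two values. Define $u^h$ recursively by
$$
v^++v^--2\bar v=-h^2\nabla U(\bar v).\tag{A.1}
$$
The fields $u^h-z$ are uniformly Lipschitz. By the Arzelà–Ascoli theorem and uniqueness for smooth $U$, they converge uniformly to $K$.

The path $\pi_0$ is moved to the two upper sides by at most $L^2$ elementary moves, each replacing one value $v^-$ by $v^+$. By (A.1), each move is a bijection of the space of values along the path and preserves Lebesgue measure. For such values $(v_k)$, put
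$$
\mathcal H=\frac1{2h}\sum_k|v_{k+1}-v_k|^2+h\sum_kU(v_k).
$$
One move changes $\mathcal H$ by
$$
h\big[U(v^+)-U(v^-)-\nabla U(\bar v)\cdot(v^+-v^-)\big]=O\big(h|v^+-v^-|^3+h^3|v^+-v^-|\big).
$$

Let $\Omega_h$ be the event that all lattice increments of $X$ and $Y$ are at most $h^{2/5}$. Its probability tends to one. On $\Omega_h$, the total change of $\mathcal H$ is $O(h^{-2}\cdot h\cdot h^{6/5})=O(h^{1/5})$.

The increments of $z$ along $\pi_0$ are independent centred Gaussians with covariance $hI$. Put $\mathcal W_h=\exp(-h\sum_{\pi_0}U(z))$. Let $\varpi^h$ and $\varpi_0^h$ be the interpolated values of $u^h$ on the upper sides and on $\pi_0$. The change of variables above gives
$$
\mathbb E[F(\varpi^h)\mathcal W_h\mathbf 1_{\Omega_h}]\leqslant e^{Ch^{1/5}}\,\mathbb E[F(\varpi_0^h)\mathcal W_h].
$$
Let $h\to0$. ∎

*Proof of Proposition 3.4.* Write $U=\frac12\Delta G$, so that $\|G\|_\infty+\|\nabla G\|_\infty\leqslant CM$. By Itô's formula, $\log\mathcal W$ is the sum of a bounded variable and a martingale with bounded quadratic variation. Thus $\mathcal W$ has moments of all real orders, bounded in terms of $M$ and $T_1$. Hölder's inequality and Lemma A.1 give
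$$
\mathbb EF(\varpi)\leqslant\mathbb E[F(\varpi)^{3/2}\mathcal W]^{2/3}\,\mathbb E[\mathcal W^{-2}]^{1/3}\leqslant C\,\mathbb E[F(u_0)^{3/2}\mathcal W]^{2/3}\leqslant C\|F(u_0)\|_2 .
$$
Every horizontal or vertical segment in $D$ lies on an upper side of a subtriangle based on the initial line. The result follows from finite speed of propagation, translation invariance of the data, and reversibility of $u_0$. ∎
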